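\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}[lem]{Corollary}
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}
\newtheorem{defis}[lem]{Definitions}

\begin{document}
\title{Interpolation groups and unit-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable, weakly divisible interpolation group with
order-unit is the ordered $K_0$-group of a unit-regular algebra over any
prescribed countable field. No restriction is placed on torsion or
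perforation. In particular, the countable ordered groups that arise from
simple unit-regular rings are exactly the simple interpolation groups, and
the Realization Problem for von Neumann regular rings has a positive answer
for all countable, simple, separative monoids. The proof combines a
computation of $K_0$ for a universal construction on abelian categories with
an approximation argument in the target group.
\end{abstract}

\maketitle

\section*{Introduction}

For a ring $R$, let $V(R)$ be the monoid of isomorphism classes of finitely
generated projective modules. If $R$ is von Neumann regular, then $V(R)$ is a
conical refinement monoid. The Realization Problem asks whether every
countable monoid of this kind occurs (see \cite{gdir}, \cite{survey}). Some
bound on the size is needed, since Wehrung found a counterexample of
cardinality $\aleph_2$ (\cite{wnon}). The oldest form of the question concerns
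unit-regular rings, that is, regular rings of stable rank one. For such a ring
$V(R)$ is the positive cone of the interpolation group $K_0(R)$, and one asks
which groups arise in this way (\cite[Open Problem 29]{vnrr}).

The classical answers depend on some form of unperforation. Every countable
unperforated interpolation group comes from an ultramatricial algebra, by
\cite{ell} and \cite{ehs}. Goodearl produced torsion in $K_0$ of simple
unit-regular rings, but his groups are strictly unperforated (\cite{gtor}).
Finitely generated conical refinement monoids were realized in \cite{abp}, and
these are unperforated too (\cite{tame}). We refer to \cite{wild} and
\cite{super} for further work on the problem. On the other hand, there are
many simple interpolation groups that are not strictly unperforated
(\cite{pardo}, \cite{wemb}, \cite{op}). The gap matters in applications. For
instance, Ara, Pedersen and Perera study the $QB$-property for multiplier
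rings of simple regular rings of stable rank one under the hypothesis of
strict unperforation, and they point out that no ring violating it was known
(\cite[\S 3]{app}).

We show that in the countable simple case interpolation is the only
restriction (Corollary \ref{simple}). Our main result covers non-simple groups
as well. An ordered group is \emph{weakly divisible} if every positive element
has the form $2y+3z$ with $y,z\geq 0$. For an interpolation group this just
means that no ideal has $\Z$ as a quotient by an ideal
(cf.\ \cite[Theorem 3.4]{agps}). We prove in Theorem \ref{main} that
\emph{every countable, weakly divisible interpolation group with order-unit is
$K_0$ of a unit-regular ring}. Together with the purely infinite case, settled
in \cite{agp}, this realizes every countable, simple, separative, conical
refinement monoid by a simple regular $QB$-ring (Corollary \ref{qb}).

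The ring is obtained as an endomorphism ring in a direct limit of abelian
categories. There is one basic step, which gives two subobjects of an object a
common complement. It serves both to split monomorphisms and to create
isomorphisms. In Section 1 we compute its effect on the ordered Grothendieck
group (Theorem \ref{complement}). Apart from the intended relation, it adds
only free generators, finite-dimensional representations detect these, and no
new inequalities appear among the old classes. The step is modelled on the
universal constructions of Bergman \cite{berg} and Schofield \cite{sch}, and
our reduced objects are analogues of bound modules. The detection statement
rests on Auslander's theorem that dimensions of Hom-spaces determine a module,
with the proof due to Bongartz \cite{bon}. A related use of ranks of linear
pencils appears in \cite{dkmv}.

In Section 2 we assign values in the target group to the new generators,
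finitely many at a time. Each choice is subject to infinitely many
inequalities. We keep the values in the interior of the cone spanned by the
finite-dimensional representations, so that, one ideal at a time, all but
finitely many of the inequalities hold automatically. The remaining ones are
then enforced by interpolation. The ring is assembled in Section 3.

\section{Common complements}

\begin{defis}
Throughout the paper $k$ is a countable field. A \emph{category} will mean a
$k$-linear abelian category with countably many isomorphism classes of objects
and countable Hom-sets, and functors are $k$-linear. We write $K_0(\A)$ for
the Grothendieck group of $\A$, and $K_0(\A)^+$ for the set of classes of
objects.

A \emph{point} of $\A$ is an exact functor $w$ from $\A$ to finite-dimensional
vector spaces. The induced homomorphism $K_0(\A)\to\Z$ is also denoted by $w$.
Finite direct sums of points are points, and so is $w\otimes N$ for a
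finite-dimensional space $N$. If $Z$ is a subgroup of $K_0(\A)$, a
\emph{$Z$-point} is a point with $w(Z)=0$. We say that $Z$ is \emph{closed}
if:
\begin{itemize}
\item[(C1)] every object killed by all $Z$-points has its class in $Z$;
\item[(C2)] $K_0(\A)/Z$ is the direct sum of a finite group and a free abelian
group, and every element of it killed by all $Z$-points is torsion.
\end{itemize}
The class of direct sums of a finite group and a free group is stable under
subgroups, finite products and quotients by finitely generated subgroups.
\end{defis}

\begin{lem}\label{closed}
Finite intersections of closed subgroups are closed. If $Z$ is closed,
$z\in K_0(\A)$, and the values of the $Z$-points at $z$ are either all zero or
of both signs, then $Z+\Z z$ is closed.
\end{lem}
\begin{proof}
The first assertion follows from the embedding of $K_0(\A)/(Z_1\cap Z_2)$ into
$K_0(\A)/Z_1\times K_0(\A)/Z_2$. The second is clear if all the values are
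zero.

Otherwise, let $w$ and $w'$ be $Z$-points with $w(z)=a>0$ and $w'(z)=-b<0$.
Then $w^b\oplus (w')^a$ is a $(Z+\Z z)$-point. Thus every $Z$-point is a
summand of a $(Z+\Z z)$-point, which gives (C1). If $x$ is killed by all
$(Z+\Z z)$-points, then $w(x)/w(z)=w'(x)/w'(z)$ for all $w$, $w'$ as above.
Hence there is a rational number $c$ with $w(x)=c\,w(z)$ for every $Z$-point
$w$, and a non-zero multiple of $x$ lies in $Z+\Z z$.
\end{proof}

\begin{defis}\label{triples}
Fix subobjects $A_1$, $A_2$ of an object $B$ of $\A$, and a subgroup $Z$ of
$K_0(\A)$ containing $z=[A_1]-[A_2]$. Put $L=K_0(\A)/Z$, preordered by the
image $L^+$ of $K_0(\A)^+$.

A \emph{pair} $p=(w,V)$ consists of a $Z$-point $w$ and a common complement
$V$ of $wA_1$ and $wA_2$ in $wB$. Over any field, two subspaces of equal
dimension have a common complement. Applying this in a quotient of $wB$, we
see that a subspace meeting both $wA_i$ trivially lies in a common complement.
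Dually, a subspace whose sum with each $wA_i$ is $wB$ contains one.

Let $\T$ be the category of triples $T=(Y,U,f)$, where $Y$ is an object of
$\A$, $U$ is a finite-dimensional space and $f\colon Y\to B\otimes U$ is a
morphism. We often omit $f$. Kernels and cokernels in $\T$ are formed
componentwise. For a pair $p$, let $H^0_p(T)$ and $H^1_p(T)$ be the kernel and
cokernel of
\[
wY\longrightarrow (wB/V)\otimes U\,.
\]
A short exact sequence in $\T$ gives the usual six-term exact sequence. The
function $\chi(T)=[Y]-(\dim U)[A_1]\in L$ is additive on short exact
sequences, and
\[
\dim H^0_p(T)-\dim H^1_p(T)=w(\chi(T))\,.
\]

Let $\cP$ be the class of objects with $H^1_p=0$ for all $p$, and $\cQ$ the
class with $H^0_p=0$ for all $p$. Both are closed under extensions. Moreover
$\cP$ is closed under quotients and $\cQ$ under subobjects. The objects
$(Y,0)$ lie in $\cP$. The objects $E_i=(A_i,k)$ given by the inclusions lie in
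both classes, and $\chi(E_i)=0$.

A subobject $(Y',U')$ of $T$ is \emph{saturated} if $Y'=f^{-1}(B\otimes U')$.
Saturated subobjects satisfy both chain conditions. Every subobject lies in a
unique saturated one with the same $U'$, its \emph{saturation}, and the
quotient of the two has the form $(Y'',0)$.
\end{defis}

Until Theorem \ref{complement} we assume that \emph{$Z$ is closed and no
non-zero object of $\A$ is killed by all $Z$-points}. Then every non-zero
morphism is non-zero at some $Z$-point. Taking direct sums, we can find a
$Z$-point that is injective on any finitely many given finite-dimensional
spaces of morphisms. This is the meaning of \emph{sufficiently faithful}
below.

\begin{lem}\label{tests}
Let $T=(Y,U,f)$ be an object of $\T$.
\begin{itemize}
\item[(i)] Assume that $f$ is a monomorphism and that neither $E_i$ embeds in
$T$. Then there is a pair $(w,V)$ such that the image of $wY$ in
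$(wB/V)\otimes U$ contains no subspace $(wB/V)\otimes u$ with $u\neq 0$.
\item[(ii)] Assume that $\Hom(T,E_i)=0$ for $i=1,2$. Let $w$ be a sufficiently
faithful $Z$-point and put $\tilde w=\Hom(wY,w(-))$. Then
\[
\beta\colon U^*\to\tilde wB\,,\qquad \beta(\lambda)=w((1\otimes\lambda)f)\,,
\]
is injective, and there is a pair $p=(\tilde w,V)$ with $\beta(U^*)\subset V$.
If $U\neq 0$, then $H^0_p(T)\neq 0$.
\end{itemize}
\end{lem}
\begin{proof}
(i). By hypothesis $A_i\otimes u\not\subset Y$ for $u\neq 0$. In other words,
the linear maps $U\to\Hom(A_i,(B\otimes U)/Y)$ are injective. So for a
sufficiently faithful $w$ we have $wA_i\otimes u\not\subset wY$ for all
$u\neq 0$. Let $N\subset (wB\otimes U)^*$ be the annihilator of $wY$, and
define
\[
\gamma\colon wB\otimes N\to U^*\,,\qquad
\gamma(b\otimes\nu)(u)=\nu(b\otimes u)\,.
\]
Then $\gamma$ maps each $wA_i\otimes N$ onto $U^*$, so there is a pair
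$(w\otimes N,V)$ with $V\subset\ker\gamma$. The functional
$b\otimes\nu\otimes u\mapsto\nu(b\otimes u)$ vanishes on $V\otimes U$ and on
$wY\otimes N$. It does not vanish on $(wB\otimes N)\otimes u$ for any
$u\neq 0$. Hence this pair is as required.

(ii). The hypothesis says that the linear maps $U^*\to\Hom(Y,B/A_i)$ are
injective. Hence $\beta$ is injective and its image meets each $\tilde wA_i$
trivially, so $V$ exists. The identity of $wY$ is an element of $\tilde wY$
whose image lies in $\beta(U^*)\otimes U$. It therefore belongs to $H^0_p(T)$,
and it is non-zero if $U\neq 0$.
\end{proof}

\begin{lem}\label{signs}
Every object of $\cP$ has a finite filtration with factors of the form $E_i$
or $(Y,0)$. Moreover, $\chi\geq 0$ on $\cP$ and $\chi\leq 0$ on $\cQ$.
\end{lem}
\begin{proof}
We use induction on $\dim U$. Let $T\in\cP$. After factoring out $(\ker f,0)$
we may assume that $f$ is a monomorphism. If $U\neq 0$, Lemma \ref{tests}(i)
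shows that $T$ contains some $E_i$, and we pass to $T/E_i$. This gives the
filtration, and hence $\chi(T)\geq 0$.

Let $T\in\cQ$. If $U=0$, then $Y$ is killed by all $Z$-points, so $T=0$.
Otherwise Lemma \ref{tests}(ii) gives a non-zero morphism $T\to E_i$. Its
image is $(A',k)$ with $A'\subset A_i$, and $\chi(A',k)=-[A_i/A']\leq 0$. The
induction hypothesis applies to its kernel.
\end{proof}

\begin{defis}
An object of $\T$ is \emph{reduced} if it has no non-zero subobject in $\cP$
and no non-zero quotient in $\cQ$. A reduced object satisfies the hypotheses
of both parts of Lemma \ref{tests}. In particular, a morphism between reduced
objects is determined by its component on $U$, so the Hom-spaces between them
are finite-dimensional. Reduced objects are closed under finite sums and
summands, and they therefore satisfy the Krull--Schmidt theorem. Let $\Gamma$
be their Grothendieck group with respect to direct sums. It is free on the
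indecomposable reduced objects.

Every $T$ has a smallest subobject $T_1$ with $T/T_1\in\cQ$. Indeed, the
subobjects with quotient in $\cQ$ are saturated and closed under finite
intersections. Next, $T_1$ has a largest subobject $T_0$ in $\cP$, because its
subobjects in $\cP$ are closed under finite sums and saturation. Both $T_0$
and $T_1$ are functorial in $T$, and $T^r=T_1/T_0$ is reduced. Put
\[
h(T)=\chi(T_0)+[T^r]\in L\oplus\Gamma\,.
\]
This function is additive on direct sums.

A pair $p=(w,V)$ defines a homomorphism $p\colon L\oplus\Gamma\to\Z$, given by
$w$ on $L$ and by $\dim H^0_p$ on reduced objects. The six-term sequence
yields
\begin{equation}\label{dim}
p(h(T))=\dim H^0_p(T)\,.\tag{$*$}
\end{equation}
\end{defis}

\begin{lem}\label{separate}
For every non-zero $\gamma$ in $\Gamma$ there are pairs $(w,V)$ and $(w,V')$,
with the same point $w$, that take different values at $\gamma$.
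\end{lem}
\begin{proof}
Up to sign, $\gamma=[T]-[T']$, where $T$ and $T'$ are reduced, $T\neq 0$, and
they have no common indecomposable summand.

We first find a reduced $X$ with $\dim\Hom(X,T)\neq\dim\Hom(X,T')$, following
\cite{bon}. Suppose that there is none. Take $g\colon T\to (T')^n$ whose
components span $\Hom(T,T')$, and let $C$ be its cokernel. Then $C_1=C$, so
for every reduced $S$ we have an exact sequence
\[
0\to\Hom(C^r,S)\to\Hom((T')^n,S)\to\Hom(T,S)\,.
\]
The last map is onto for $S=T'$. Comparing dimensions, it is onto for $S=T$.
Hence $g$ splits, which contradicts the Krull--Schmidt theorem.

Fix such an $X$, and let $S$ stand for either of $T$ and $T'$. Apply Lemma
\ref{tests}(ii) to $X$ with a sufficiently faithful point $w_0$. We get a pair
$p_2=(w_2,V_2)$ and a subspace $V_X=\beta(U_X^*)$ of $V_2$. Identify
$V_X\otimes U_S$ with $\Hom(U_X,U_S)$. Its intersection with $w_2Y_S$ consists
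of the linear maps $\alpha$ with $(1\otimes\alpha)(w_0Y_X)\subset w_0Y_S$.
Since $w_0$ is sufficiently faithful, these are the morphisms $X\to S$. Thus
\[
\dim\big(w_2Y_S\cap (V_X\otimes U_S)\big)=\dim\Hom(X,S)\,.
\]

Let $p_1=(w_1,V_1)$ be given by Lemma \ref{tests}(i) for $T\oplus T'$, and put
$m=\dim\Hom(V_2,w_1B/V_1)$. For a subspace $W$ of $V_2$, choose a linear map
$\xi\colon V_2\to (w_1B/V_1)^m$ whose components span the space of maps
vanishing on $W$. Put $w=w_1^m\oplus w_2$ and
\[
V^W=\{(b,v)\in (w_1B)^m\oplus V_2\mid b+V_1^m=\xi(v)\}\,.
\]
This space has the right dimension and meets each $wA_i$ trivially, so
$p=(w,V^W)$ is a pair.

The projection $H^0_p(S)\to H^0_{p_2}(S)$ has kernel $H^0_{p_1}(S)^m$. An
element $y$ belongs to its image exactly when $(\eta\otimes 1)y$ lies in the
image of $w_1Y_S$ for every $\eta\colon V_2\to w_1B/V_1$ vanishing on $W$.
Take $\eta$ of rank one. By the choice of $p_1$, the condition forces
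$(\mu\otimes 1)y=0$ for every functional $\mu$ on $V_2$ vanishing on $W$. It
is therefore equivalent to $y\in W\otimes U_S$, and
\[
\dim H^0_p(S)=m\dim H^0_{p_1}(S)+\dim\big(w_2Y_S\cap (W\otimes U_S)\big)\,.
\]
The values at $\gamma$ of the pairs obtained from $W=V_X$ and $W=0$ thus
differ by $\dim\Hom(X,T)-\dim\Hom(X,T')$.
\end{proof}

The next lemma is what allows perforation to survive the construction.

\begin{lem}\label{reflect}
Let $0\to R\to S\xrightarrow{g}T$ be exact in $\T$. If $h(R)-h(S)+h(T)$
belongs to $L$, then it belongs to $L^+$.
\end{lem}
\begin{proof}
By hypothesis we may fix an isomorphism $S^r\cong R^r\oplus T^r$. We must show
that $\chi(S_0)\leq\chi(R_0)+\chi(T_0)$.

For a subobject $S'$ with $S_0\subset S'\subset S_1$, put $R'=R_1\cap S'$ and
$T'=g(S')+T_0$. Then $R_0\subset R'\subset R_1$ and
$T_0\subset T'\subset T_1$. The object $(R\cap S')/R'$ embeds in $R/R_1$, so
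it lies in $\cQ$. The object $T'/g(S')$ is a quotient of $T_0$, so it lies in
$\cP$. By Lemma \ref{signs},
\[
\chi(S')=\chi(R\cap S')+\chi(g(S'))\leq\chi(R')+\chi(T')\,.
\]

The subobject $R'/R_0\oplus T'/T_0$ of $R^r\oplus T^r$ corresponds to a
subobject $S''/S_0$ of $S^r$. Let $\Phi(S')$ be the saturation of $S''$. It
lies between $S_0$ and $S_1$, and $\chi(S'')\leq\chi(\Phi(S'))$. The map
$\Phi$ preserves inclusions, so the chain
$S_0\subset\Phi(S_0)\subset\Phi^2(S_0)\subset\cdots$ ends at a fixed point
$S'$. For this $S'$ we get
\begin{align*}
\chi(R')-\chi(R_0)+\chi(T')-\chi(T_0)&=\chi(S'')-\chi(S_0)\\
&\leq\chi(S')-\chi(S_0)\\
&\leq\chi(R')+\chi(T')-\chi(S_0)\,,
\end{align*}
which is the required inequality.
\end{proof}

\begin{theor}\label{complement}
Let $A_1$, $A_2$ be subobjects of an object $B$ in a category $\A$, and put
$z=[A_1]-[A_2]$. There are a category $\A'$ and an exact functor
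$\iota\colon\A\to\A'$ such that $\iota A_1$ and $\iota A_2$ have a common
complement in $\iota B$. Moreover, there is an inclusion-preserving map
$Z\mapsto Z'$, from closed subgroups of $K_0(\A)$ containing $z$ to closed
subgroups of $K_0(\A')$, with the following properties.
\begin{itemize}
\item[(i)] $\iota$ induces an injection $K_0(\A)/Z\to K_0(\A')/Z'$ with free
cokernel.
\item[(ii)] An element of $K_0(\A')^+$ that lies in $\iota K_0(\A)+Z'$ lies in
$\iota (K_0(\A)^+)+Z'$.
\item[(iii)] Every $Z$-point extends along $\iota$ to a $Z'$-point.
\end{itemize}
\end{theor}
\begin{proof}
Let $Z$ be any subgroup containing $z$. Let $\A_Z$ be the quotient of $\A$ by
the Serre subcategory of objects killed by all $Z$-points, and let $\T_Z$ be
the category of triples over $\A_Z$. Write $\mathrm{mod}\,\T_Z$ for the
category of finitely presented contravariant functors on $\T_Z$, and put
$\widehat T=\Hom(-,T)$. This category is abelian, and each object $F$ has a
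projective resolution
\[
0\to\widehat R\to\widehat S\to\widehat T\to F\to 0
\]
with $0\to R\to S\to T$ exact (\cite{aus}). Consequently, a left exact functor
on $\T_Z$ extends to an exact functor on $\mathrm{mod}\,\T_Z$. In particular,
each $H^0_p$ extends to a point.

Let $\B_Z$ be the quotient of $\mathrm{mod}\,\T_Z$ by the Serre subcategory of
objects killed by all these points. All the operations involved preserve
countability. Exactness of a complex in $\B_Z$ can be tested at the pairs.
Hence the functor $\iota_Z\colon\A\to\B_Z$ sending $Y$ to $\widehat{(Y,0)}$ is
exact. For the same reason, the morphism $(B,k,1_B)\to (B,0)$ gives a common
complement of $\iota_ZA_1$ and $\iota_ZA_2$ in $\iota_ZB$, since at $(w,V)$ it
becomes the inclusion of $V$ in $wB$.

For $Z\subset Z_1$, the exact functor $\T_Z\to\T_{Z_1}$ induces an exact
functor $\B_Z\to\B_{Z_1}$. These functors are compatible with each other, with
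the $\iota_Z$, and with evaluation at pairs. Put $\A'=\B_{\Z z}$ and
$\iota=\iota_{\Z z}$, and let $Z'$ be the kernel of
\[
K_0(\A')\longrightarrow K_0(\B_Z)/\iota_Z(Z)\,.
\]
Then $Z\mapsto Z'$ preserves inclusions.

Now let $Z$ be closed. By (C1), the preceding lemmas apply to $\A_Z$ and the
image of $Z$, with $L=K_0(\A)/Z$. The Euler characteristic
$h(F)=h(R)-h(S)+h(T)$ defines a homomorphism on $K_0(\mathrm{mod}\,\T_Z)$. By
\eqref{dim}, $p(h(F))$ is the dimension of $F$ at $p$. Suppose that $F$
vanishes at all pairs. Then $h(F)\in L$ by Lemma \ref{separate}, so by Lemma
\ref{reflect} it is the class of an object of $\A_Z$. This object is killed by
all $Z$-points, and therefore $h(F)=0$. Since $h(Y,0)=[Y]$, we obtain a
surjective homomorphism
\[
h\colon K_0(\B_Z)/\iota_Z(Z)\longrightarrow L\oplus\Gamma\,.
\]

In $\B_Z$ we have $\widehat T\cong\widehat{T_1}$ and an exact sequence
$0\to\widehat{T_0}\to\widehat{T_1}\to\widehat{T^r}\to 0$. The filtration of
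Lemma \ref{signs} shows that $[\widehat{T_0}]=\iota_Z\chi(T_0)$ modulo
$\iota_Z(Z)$. As the classes $[\widehat T]$ generate $K_0(\B_Z)$, the map
$l+[T]\mapsto\iota_Z(l)+[\widehat T]$ is a left inverse for $h$. Thus $h$ is
an isomorphism.

It follows that $K_0(\A')/Z'$ is a subgroup of $L\oplus\Gamma$ containing $L$,
which proves (i). Lemma \ref{reflect} gives (ii). Every pair $(w,V)$ defines a
$Z'$-point extending $w$, which gives (iii). An object killed by these points
vanishes in $\B_Z$, so $Z'$ satisfies (C1). Finally, (C2) for $Z'$ follows
from Lemma \ref{separate} and (C2) for $Z$.
\end{proof}

\section{Approximate ranks}

\begin{defis}\label{groups}
An \emph{interpolation group} is a partially ordered abelian group $G$ in
which $a_1,a_2\leq b_1,b_2$ implies $a_1,a_2\leq c\leq b_1,b_2$ for some $c$.
Equivalently, $G^+$ has the refinement property. In this section $G$ is an
interpolation group with an order-unit.

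An \emph{ideal} is a directed convex subgroup, and $\gen g$ is the ideal
generated by an element $g$ of $G^+$. The ideals form a distributive lattice
under sum and intersection, and quotients by ideals are interpolation groups
(see \cite[Chapter 2]{poag}). For ideals $I$ and $J$ we have
\begin{equation}\label{meet}
(G^++I)\cap (G^++J)=G^++(I\cap J)\,.\tag{$\dagger$}
\end{equation}
Indeed, if $x+a\geq 0$ and $x+b\geq 0$ with $a\in I^+$ and $b\in J^+$, we
interpolate between $0,-x$ and $a,b$.

We order $G_\Q=G\otimes\Q$ by the non-negative rational multiples of $G^+$.
Clearing denominators and torsion shows that $G_\Q^+$ has refinement. For $e$,
$e'$ in $G_\Q^+$ we write $e\asymp e'$ if each is below a multiple of the
other.

We shall use three standard facts.
\begin{itemize}
\item[(a)] In a distributive lattice of subgroups, finitely many pairwise
compatible congruences have a common solution.
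\item[(b)] If subspaces $W_1,\dots,W_r$ of a vector space generate a
distributive lattice, then the space is a direct sum of subspaces $G_\tau$,
for $\tau\subset\{1,\dots,r\}$, with $W_j=\bigoplus_{\tau\ni j}G_\tau$.
\item[(c)] (Gordan's lemma.) Finitely generated submonoids of abelian groups
are stable under finite intersections, and under preimages by homomorphisms
defined on finitely generated groups.
\end{itemize}
\end{defis}

\begin{lem}\label{interp}
Let $I$ be an ideal of $G$.
\begin{itemize}
\item[(i)] Let $q,c_1,\dots,c_r\in G$, $b_1,\dots,b_s\in G^+$ and $N\geq 1$.
Assume that all $c_l+iq$ and $b_l+iq$ are positive modulo $I$ for
$0\leq i\leq N$. Then there is $\varepsilon$ in $G^+$ with
$N\varepsilon\leq b_l$ for all $l$, such that $q+\varepsilon$ and all
$c_l-N\varepsilon$ are positive modulo $I$.
\item[(ii)] Assume that $G$ is weakly divisible, and let $\xi\in I\otimes\Q$.
There is $x$ in $I^+$ such that, for each rational $t>0$, some $y$ in $I$
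satisfies $-tx\leq\xi-y\leq tx$.
\end{itemize}
\end{lem}
\begin{proof}
(i). We first work in $G/I$, and let $c$ range over all the $c_l$ and $b_l$.
The set $D$ of common upper bounds of $0$ and $-q$ is downward directed. We
choose $\varepsilon_1,\dots,\varepsilon_N$ in $D$ successively so that
\[
c-\varepsilon_1-\dots-\varepsilon_j+iq\geq 0\qquad (0\leq i\leq N-j)\,.
\]
This is possible because the displayed elements with $i<N-j$ belong to $D$,
and we may take $\varepsilon_{j+1}$ below all of them. An element of $D$ below
all the $\varepsilon_j$ satisfies every requirement modulo $I$.

Lift it to $\varepsilon$ in $G^+$ and fix $l$. Since $N\varepsilon\leq b_l+a$
for some $a$ in $I^+$, refinement gives decompositions $\varepsilon=x_i+a_i$,
for $1\leq i\leq N$, with $x_i\geq 0$, $a_i\in I^+$ and $\sum x_i\leq b_l$.
Interpolate $\varepsilon'$ between $0$, $\varepsilon-\sum a_i$ and
$x_1,\dots,x_N$. Then $0\leq\varepsilon'\leq\varepsilon$,
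$\varepsilon-\varepsilon'\in I$ and $N\varepsilon'\leq b_l$. Repeat this for
each $l$.

(ii). It suffices to treat $\xi=x/n$ with $x$ in $I^+$. Iterating weak
divisibility $d$ times, write $x=\sum m_\alpha y_\alpha$ with
$y_\alpha\geq 0$ and $m_\alpha\geq 2^d$. Then
$y=\sum\lfloor m_\alpha/n\rfloor y_\alpha$ satisfies
$0\leq\xi-y\leq\sum y_\alpha\leq 2^{-d}x$.
\end{proof}

\begin{defis}
Let $H$ be a finitely generated subgroup of $K_0(\A)$ and let $Z$ be closed.
By (C2), the restrictions of the $Z$-points to $H$ span the finite-dimensional
space $\Hom(H/(H\cap Z),\Q)$. A finite non-empty family of $Z$-points is
\emph{spanning} if its restrictions span this space. A $Z$-point is
\emph{interior} if it is the direct sum of a spanning family.

Write $v\otimes e$ for the homomorphism $x\mapsto v(x)e$. For $g$ in $G_\Q^+$,
a homomorphism $\rho\colon H\to G_\Q$ is \emph{of type $(Z,g)$} if
$\rho=\sum w_i\otimes e_i$, where $(w_i)$ is a spanning family of $Z$-points
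and $e_i\asymp g$ for all $i$.
\end{defis}

\begin{lem}\label{types}
Let $Z$, $Z_1$ and $Z_2$ be closed, and let $\rho$ be of type $(Z,g)$.
\begin{itemize}
\item[(i)] If $v\colon H\to\Q$ vanishes on $H\cap Z$, there is $t>0$ such that
$\rho+v\otimes x$ is of type $(Z,g)$ whenever $-tg\leq x\leq tg$. Any finite
set of $Z$-points can be included in the family representing $\rho$. If
$\rho'$ is of type $(Z,g')$, then $\rho+\rho'$ is of type $(Z,g+g')$.
\item[(ii)] $\rho$ is a finite non-empty sum of terms $w\otimes e$, with $w$
an interior $Z$-point and $e\asymp g$.
\item[(iii)] The union of spanning families for $Z_1$ and $Z_2$ is spanning
for $Z_1\cap Z_2$.
\item[(iv)] Let $z\in H$, and let $w$ be an interior $Z$-point with $w(z)=0$.
Then $Z+\Z z$ is closed, and $w\otimes e$ is of type $(Z+\Z z,e)$ for every
$e\geq 0$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\rho=\sum_{i=1}^m w_i\otimes e_i$.

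(i). Express $v$ in terms of the $w_i$ and adjust the coefficients. To include
a point $w$, write $\rho=(\rho-w\otimes tg)+w\otimes tg$ with $t$ small. For
the last assertion, represent $\rho$ and $\rho'$ by the same family.

(ii). Put $w=\bigoplus w_i$ and $e=\sum e_i$. For large $n$ use
\[
\rho=\sum_i (w_i^n\oplus w)\otimes\frac1n\Big(e_i-\frac{e}{n+m}\Big)\,.
\]

(iii). The annihilator of an intersection of two subspaces of $H\otimes\Q$ is
the sum of their annihilators.

(iv). The members of a spanning family with sum $w$ take both signs at $z$, or
else they all vanish at $z$. In the second case every $Z$-point vanishes at
$z$. So Lemma \ref{closed} applies. Let $w'$ be an interior $(Z+\Z z)$-point.
For large $n$, the restriction of $nw-w'$ to $H$ is a positive rational
combination of $Z$-points. Hence $d(nw-w')=w''$ on $H$, for some $d\geq 1$ and
some $Z$-point $w''$. Then $w''(z)=0$, and on $H$ we have
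$w\otimes e=w'\otimes (e/n)+w''\otimes (e/dn)$.
\end{proof}

\begin{defis}\label{rank}
Let $\varphi\colon K_0(\A)\to G$ be a group homomorphism, not necessarily
positive, and let $H$ be a finitely generated subgroup of $K_0(\A)$. For a
closed subgroup $Z$, let $H^Z$ be the group of elements having a non-zero
multiple in $H+Z$. By (C2), $H^Z/Z$ is finitely generated and $K_0(\A)/H^Z$ is
free.

For an ideal $I$ of $G$, we call $(Z,I)$ \emph{good} if some finitely
generated submonoid of $G^++I$ contains $\varphi(Z)$ and
$\varphi(H^Z\cap K_0(\A)^+)$. This forces $\varphi(Z)\subset I$. If
$(Z_1,I_1)$ and $(Z_2,I_2)$ are good, then so is $(Z_1\cap Z_2,I_1\cap I_2)$,
by \eqref{meet} and Gordan's lemma.

Given closed subgroups $Z_1,\dots,Z_r$, elements $g_1,\dots,g_r$ of $G^+$ and
a subset $\sigma$ of $\{1,\dots,r\}$, put
\[
Z_\sigma=\bigcap_{j\in\sigma}Z_j\,,\qquad
I_\sigma=\sum_{j\notin\sigma}\gen{g_j}\,,\qquad
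J_\sigma=\bigcap_{j\in\sigma}\gen{g_j}\,.
\]
We say that $(\varphi,H)$ is an \emph{approximate rank} on $\A$ if there are
such data, with $\sum g_j$ an order-unit, for which:
\begin{itemize}
\item[(R1)] as a map to $G_\Q$, the restriction $\varphi|_H$ equals
$\sum_j\rho_j$, with $\rho_j$ of type $(Z_j,g_j)$;
\item[(R2)] $(Z_\sigma,I_\sigma)$ is good for every $\sigma$.
\end{itemize}
For $\sigma=\emptyset$, condition (R2) says that $\varphi$ has finitely
generated image. For $\sigma=\{1,\dots,r\}$ it implies that $\varphi$ is
positive on $H\cap K_0(\A)^+$.
\end{defis}

We now show that $H$ can be enlarged at will. This is the only place where
weak divisibility is needed.

\begin{prop}\label{enlarge}
Assume that $G$ is weakly divisible. Let $(\varphi,H)$ be an approximate rank
on $\A$, and let $H_1$ be a finitely generated subgroup containing $H$. Then
there is an approximate rank $(\varphi_1,H_1)$ with $\varphi_1|_H=\varphi|_H$.
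\end{prop}
\begin{proof}
We keep the $Z_j$ and $g_j$, and alter $\varphi$ by finitely many moves. For
non-empty $\tau$, a \emph{$\tau$-move} replaces $\varphi$ by
$\varphi+v\otimes\varepsilon$, where $v\colon K_0(\A)\to\Z$ vanishes on
$H+Z_\tau$ and $\varepsilon\in J_\tau$. The image of $\varphi$ remains
finitely generated. If $\tau\not\subset\sigma$, then
$\varepsilon\in I_\sigma$. If $\tau\subset\sigma$, then $v$ vanishes on
$H^{Z_\sigma}$. Hence:
\begin{itemize}
\item[(1)] No move changes $\varphi$ on $H$, and no move changes $\varphi$
modulo $I_\sigma$ on $H^{Z_\sigma}$. In particular, we always have
$\varphi(Z_\sigma)\subset I_\sigma$.
\end{itemize}
On $H_1$ we can write $v=\sum_{j\in\tau}v_j$, where $v_j\colon H_1\to\Q$
vanishes on $H_1\cap Z_j$. Lemma \ref{types}(i) therefore gives:
\begin{itemize}
\item[(2)] If a homomorphism satisfies (R1) on $H_1$, it still does after
adding $v\otimes x$, provided that $-tg_j\leq x\leq tg_j$ for all $j\in\tau$,
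with $t$ small enough.
\end{itemize}

\emph{Step 1: condition} (R1) \emph{for $H_1$.} Write
$\rho_j=\sum_i w_{ji}\otimes e_{ji}$. By Lemma \ref{types}(i) we may assume
that each family $(w_{ji})_i$ is spanning for $H_1$. The formula
$\rho=\sum_{j,i}w_{ji}\otimes e_{ji}$ defines a homomorphism
$K_0(\A)\to G_\Q$ that satisfies (R1) on $H_1$. The difference $\varphi-\rho$
has finitely generated image, vanishes on $H$, and maps each $Z_\sigma$ into
$I_\sigma\otimes\Q$.

Decompose $G_\Q=\bigoplus G_\tau$ as in \ref{groups}(b), for the subspaces
$\gen{g_j}\otimes\Q$. Then $G_\emptyset=0$, $G_\tau\subset J_\tau\otimes\Q$,
and $I_\tau\otimes\Q$ has zero component in $G_\tau$. So the component of
$\varphi-\rho$ in $G_\tau$ vanishes on $H+Z_\tau$. Choosing a basis of its
image, we write this component as a finite sum of terms $v\otimes\xi$, with
$v$ as in a $\tau$-move and $\xi\in J_\tau\otimes\Q$. Approximate each $\xi$
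by an element $y$ of $J_\tau$, using Lemma \ref{interp}(ii), and subtract
$v\otimes y$ from $\varphi$. The result is $\rho+\sum v\otimes(\xi-y)$ as a
map to $G_\Q$. By (2), it satisfies (R1) on $H_1$ if the approximations are
close enough.

\emph{Step 2: condition} (R2) \emph{for $H_1$.} We treat the sets $\sigma$ in
order of increasing cardinality. For $\sigma$ we use only $\sigma$-moves that
preserve (R1) on $H_1$. These do not change $\varphi$ modulo the ideal of any
set already treated, so they preserve the goodness obtained earlier. There is
nothing to do for the empty set.

Fix $\sigma\neq\emptyset$, and write $\geq_\sigma$ for the order modulo
$I_\sigma$. Let $\Lambda=H_1^{Z_\sigma}/Z_\sigma$, and let $C$ be the image of
$H_1^{Z_\sigma}\cap K_0(\A)^+$ in $\Lambda$. The current form of (R1) gives,
for $x$ in $\Lambda$,
\begin{equation}\label{numerical}
\varphi(x)\equiv\sum_{j\in\sigma}\sum_i w_{ji}(x)\,e_{ji}
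\pmod{I_\sigma\otimes\Q}\,,\tag{$\ddagger$}
\end{equation}
with $e_{ji}\asymp g_j$. The points occurring here have the torsion subgroup
of $\Lambda$ as their common kernel.

For $j\in\sigma$, let $M_j$ be a monoid witnessing goodness for
$\sigma\setminus\{j\}$ and $H_1$. It contains $\varphi(Z_\sigma)$, so we may
define
\[
\widehat C=\{x\in\Lambda\mid w_{ji}(x)\geq 0\text{ and }\varphi(x)\in M_j
\text{ for all }j\in\sigma\text{ and all }i\}\,.
\]
This monoid contains $C$, and it is finitely generated by Gordan's lemma. We
keep it fixed while treating $\sigma$. Define the \emph{size} of $x$ in
$\widehat C$ by $|x|=\sum_{j\in\sigma}\sum_i w_{ji}(x)$. There are finitely
many elements of each size. By (C1), the non-zero elements of $C$ have
positive size.

Since $I_{\sigma\setminus\{j\}}=I_\sigma+\gen{g_j}$, we have:
\begin{itemize}
\item[(3)] For each $x$ in $\widehat C$ there is $m$ with
$\varphi(x)+mg_j\geq_\sigma 0$ for all $j\in\sigma$.
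\end{itemize}
This remains true after any $\sigma$-move. Take a finite generating set of
$\widehat C$, and let $c_1,\dots,c_d$ be its members of positive size. The
other members are torsion. By \eqref{numerical} there is $n$ such that, for
each $l$, we have $n\varphi(c_l)\geq_\sigma g_j$ for some $j\in\sigma$. Every
element of $\widehat C$ has the form $y+\sum m_lnc_l$, with $m_l\geq 0$ and
$y$ in a fixed finite subset of $\widehat C$. By (3), its image is
$\geq_\sigma 0$ as soon as some $m_l$ is large. Hence there is $n_0\geq 1$
such that $\varphi\geq_\sigma 0$ on
\[
D_0=\{x\in\widehat C\mid |x|\geq n_0\}\,.
\]
The semigroup $D_0$ is finitely generated, since an element of size at least
$2n_0+\max|c_l|$ is a sum of two elements of $D_0$.

List the non-zero elements of $C\setminus D_0$ as $q_1,\dots,q_s$ in order of
decreasing size, and put $D_l=D_0\cup\{q_1,\dots,q_l\}$. Each $D_l$ is a
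finitely generated semigroup, and $D_l+C\subset D_l$. Assume that
$\varphi\geq_\sigma 0$ on $D_{l-1}$, and put $q=q_l$. We arrange that
$\varphi\geq_\sigma 0$ on $D_l$.

If $q\in H^{Z_\sigma}/Z_\sigma$, then $\varphi(q)\geq_\sigma 0$ already, by (1)
and the original condition (R2). Otherwise, choose $v\colon K_0(\A)\to\Z$
vanishing on $H^{Z_\sigma}$ with $v(q)\geq 1$. Let $c$ range over a finite
generating set of $D_{l-1}$. Since $c+iq\in D_{l-1}$, we have
\[
\varphi(c)+i\varphi(q)\geq_\sigma 0\qquad\text{for all }i\geq 0\,.
\]
Almost all multiples of $q$ lie in $D_0$. So by (3) there is $m$ with
$mg_j+i\varphi(q)\geq_\sigma 0$ for all $i\geq 0$ and all $j\in\sigma$. For
any $N$, Lemma \ref{interp}(i) now gives $\varepsilon$ in $G^+$ such that
\[
\varphi(q)+\varepsilon\geq_\sigma 0\,,\qquad
\varphi(c)\geq_\sigma N\varepsilon\,,\qquad
N\varepsilon\leq mg_j\quad (j\in\sigma)\,.
\]
In particular $\varepsilon\in J_\sigma$. Take $N$ larger than all $|v(c)|$,
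and large enough for (2) to apply with $t=m/N$. Then
$\varphi+v\otimes\varepsilon$ satisfies (R1) on $H_1$. It is $\geq_\sigma 0$
at $q$ and at every $c$, hence on $D_l$.

After $s$ steps, $\varphi\geq_\sigma 0$ on the finitely generated monoid
$D_s\cup\{0\}$, which contains $C$. Since $\varphi(Z_\sigma)$ is a finitely
generated subgroup of $I_\sigma$, it follows that $(Z_\sigma,I_\sigma)$ is good
for $H_1$.
\end{proof}

Next we carry an approximate rank through the construction of Section 1.

\begin{prop}\label{pass}
Let $\iota\colon\A\to\A'$ and $z$ be as in Theorem \ref{complement}. Let
$(\varphi,H)$ be an approximate rank on $\A$ with $z\in H$ and $\varphi(z)=0$.
Then there is an approximate rank $(\varphi',\iota H)$ on $\A'$ with
$\varphi'\iota=\varphi$.
\end{prop}
\begin{proof}
Discard the indices $j$ with $g_j=0$. Call a set $\tau$ \emph{admissible} if
$X_\tau=Z_\tau+\Z z$ is closed, and in that case let $X'_\tau$ be the closed
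subgroup given by Theorem \ref{complement}.

We claim that $\tau$ is admissible whenever $g_j\notin I_\tau$ for all
$j\in\tau$. This is clear if $\tau$ is empty. Otherwise, the points
representing the $\rho_j$ with $j\in\tau$ form a spanning family of
$Z_\tau$-points. Suppose that their values at $z$ are not all zero and do not
take both signs. Then the equation $\sum\rho_j(z)=0$ bounds a positive
multiple of some $g_j$, with $j\in\tau$, by an element of $I_\tau$. This
contradicts the hypothesis, and the claim follows from Lemma \ref{closed}.

In particular the full index set is admissible. Also, every $I_\sigma$ equals
$I_\tau$ for an admissible subset $\tau$ of $\sigma$, namely
$\tau=\{j\mid g_j\notin I_\sigma\}$.

\emph{Step 1: the homomorphism $\varphi'$.} For admissible $\tau$ we construct
homomorphisms $\varphi_\tau\colon K_0(\A')\to G/I_\tau$ with finitely
generated image, such that $\varphi_\tau(X'_\tau)=0$ and
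$\varphi_\tau\iota\equiv\varphi$ modulo $I_\tau$. We also require that
$\varphi_\tau$ reduce to $\varphi_{\tau_1}$ for every admissible
$\tau_1\subset\tau$.

Suppose this done for the proper admissible subsets of $\tau$. For two such
subsets $\tau_1$ and $\tau_2$, the ideal
$I_{\tau_1}+I_{\tau_2}=I_{\tau_1\cap\tau_2}$ belongs to an admissible subset
of both, so $\varphi_{\tau_1}$ and $\varphi_{\tau_2}$ agree modulo it. Let $I$
be the intersection of the ideals $I_{\tau_1}$ (with $I=G$ if there are none).
By \ref{groups}(a), the maps glue to a homomorphism
$\theta\colon K_0(\A')\to G/I$. It has finitely generated image, it vanishes
on $X'_\tau$, and $\theta\iota\equiv\varphi$ modulo $I$. By Theorem
\ref{complement}(i),
\[
K_0(\A')/X'_\tau\cong K_0(\A)/X_\tau\oplus F
\]
with $F$ free. Define $\varphi_\tau$ by $\varphi$ on the first summand. On
$F$, lift $\theta$ to a finitely generated subgroup of $G/I_\tau$. This
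completes the induction. Let $\varphi'$ be the map obtained for the full index
set.

For admissible $\tau$, we claim that $(X'_\tau,I_\tau)$ is good for $\varphi'$
and $\iota H$. Let $x\in K_0(\A')^+$ have a non-zero multiple in
$\iota H+X'_\tau$. By Theorem \ref{complement}(i) and (ii), $x\equiv\iota y$
modulo $X'_\tau$ for some $y$ in $K_0(\A)^+$, and $y$ has a non-zero multiple
in $H+X_\tau=H+Z_\tau$. So if the monoid $M$ witnesses the goodness of
$(Z_\tau,I_\tau)$, then $M+\varphi'(X'_\tau)$ witnesses the claim.

\emph{Step 2: intersections.} Let $\alpha$ be a non-empty collection of
admissible sets. Then
$\big(\bigcap_{\tau\in\alpha}X'_\tau,\bigcap_{\tau\in\alpha}I_\tau\big)$ is
good. By distributivity, $\bigcap_{\tau\in\alpha}I_\tau$ is the sum of the
$J_\sigma$ with $\sigma$ contained in no member of $\alpha$. Only finitely
many generators of finitely many monoids are involved here. We can therefore
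choose $x_\sigma$ in $J_\sigma^+$, for each non-empty $\sigma$, so that
goodness persists for every $\alpha$ when each $J_\sigma$ in this sum is
replaced by $\gen{x_\sigma}$.

\emph{Step 3: the new elements of $G^+$.} A \emph{term with label $\tau$} is
an expression $w\otimes e$, where $e\in G_\Q^+$ and $w$ is an interior
$Z_\tau$-point with $w(z)=0$. By Lemma \ref{types}(iv), labels are admissible.

By Lemma \ref{types}(ii), $\varphi|_H$ is a sum of expressions $w\otimes e$,
each with $w$ an interior $Z_j$-point and $e\asymp g_j$ for some $j$. Those
with $w(z)=0$ are terms with label $\{j\}$. In the others, pass to direct sums
of copies of $w$ and rescale $e$, so that $|w(z)|$ is the same for all. As
$\varphi(z)=0$, the coefficients with $w(z)>0$ have the same sum as those with
$w(z)<0$. Refining this equality, we rewrite the sum of these expressions as a
sum of terms $(w\oplus w')\otimes e''$, with labels $\{j,j'\}$. Thus
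$\varphi|_H$ is a finite sum of terms. Moreover, each $g_j$ is below a
multiple of the sum of the coefficients of the terms whose label contains $j$.

By Riesz decomposition, each $x_\sigma$ is therefore a finite sum of elements
$y$ of $G_\Q^+$ with the following property. For every $j\in\sigma$ there is a
term $w_j\otimes e_j$, whose label $\tau_j$ contains $j$, such that $y$ is
below a multiple of $e_j$. For each such $y$, subtract $ty$ from each $e_j$
and add the term
\[
\Big(\bigoplus_{j\in\sigma}w_j\Big)\otimes ty\,,\qquad
\text{with label }\bigcup_{j\in\sigma}\tau_j\supset\sigma\,.
\]
This is a term by Lemma \ref{types}(iii), and the total sum is unchanged. For
small $t>0$, the old coefficients stay in their classes for $\asymp$.

For admissible $\tau$, choose $g'_\tau$ in $G^+$ equivalent under $\asymp$ to
the sum of the coefficients of the terms with label $\tau$. Then
$\sum g'_\tau$ is an order-unit, and
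$x_\sigma\in\sum_{\tau\supset\sigma}\gen{g'_\tau}$. We check (R1) and (R2) for
the data $(X'_\tau,g'_\tau)$, indexed by the admissible sets.

By Lemma \ref{types}(iv) and (i), the sum of the terms with label $\tau$ is of
type $(X_\tau,g'_\tau)$. Extend its points to $X'_\tau$-points by Theorem
\ref{complement}(iii). Since
$H/(H\cap X_\tau)\cong\iota H/(\iota H\cap X'_\tau)$, this gives a
homomorphism on $\iota H$ of type $(X'_\tau,g'_\tau)$, and (R1) follows.

Condition (R2) for the empty collection holds because $\varphi'$ has finitely
generated image. For non-empty $\alpha$, the ideal
$\sum_{\tau\notin\alpha}\gen{g'_\tau}$ contains every $x_\sigma$ with $\sigma$
contained in no member of $\alpha$. So (R2) follows from Step 2.
\end{proof}

\section{Unit-regular rings}

\begin{theor}\label{main}
Let $G$ be a countable, weakly divisible interpolation group with order-unit
$u$, and let $k$ be a countable field. Then there is a countable unit-regular
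$k$-algebra $R$ such that
\[
(K_0(R),K_0(R)^+,[R])\cong (G,G^+,u)\,.
\]
\end{theor}
\begin{proof}
Let $\A_0$ be the category of finite-dimensional vector spaces. Put
$H_0=K_0(\A_0)=\Z$ and $\varphi_0(n)=nu$. This is an approximate rank, with
$Z_1=0$ and $g_1=u$. We construct exact functors $\A_0\to\A_1\to\cdots$ and
approximate ranks $(\varphi_n,H_n)$ such that $H_n$ maps into $H_{n+1}$, and
$\varphi_{n+1}$ agrees with $\varphi_n$ on $H_n$. Each step is one of the
following.
\begin{itemize}
\item[(a)] Adjoin the class of a given object to $H_n$, by Proposition
\ref{enlarge}.
\item[(b)] Given $g$ in $G^+$, pass to $\A_n\times\A_0$, with
$H_{n+1}=H_n\oplus\Z$ and $\varphi_{n+1}(x,m)=\varphi_n(x)+mg$.
\item[(c)] Given subobjects $A_1$, $A_2$ of an object $B$, whose classes lie
in $H_n$ and have the same value, give them a common complement, by
Proposition \ref{pass}.
\end{itemize}
In (b) we use the data $(Z_j\oplus\Z,g_j)$ together with
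$(K_0(\A_n)\oplus 0,g)$. Condition (R1) is immediate. For (R2), add
$\mathbb{N}g$ or $\Z g$ to the old witnessing monoid, according as $\sigma$
does or does not contain the new index.

Every stage presents countably many tasks. By the usual diagonal enumeration
we can arrange three things. The class of every object of every $\A_n$
eventually enters some $H_m$. Step (b) is performed for every $g$. Step (c) is
eventually performed for the image of every triple $(A_1,A_2,B)$, from any
$\A_n$, in which $A_1$ and $A_2$ acquire the same value.

Let $\A_\infty$ be the direct limit, which is an abelian category. Each object
$Y$ has a well-defined eventual value $\psi(Y)$, which lies in $G^+$ by (R2).
Thus $\psi$ is a homomorphism from the monoid of isomorphism classes of
$\A_\infty$ to $G^+$, and it is surjective by (b). If $\psi(P)=\psi(Q)$, then
by (c) the subobjects $P$ and $Q$ of $P\oplus Q$ have a common complement, so
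$P\cong Q$. Hence $\psi$ is an isomorphism.

Step (c) with $A_1=A_2$ shows that the kernel and the image of every morphism
in $\A_\infty$ are direct summands. All endomorphism rings in $\A_\infty$ are
therefore regular. Choose $P$ with $\psi(P)=u$, and put $R=\mathrm{End}(P)$.
Since $u$ is an order-unit, every object is a summand of some $P^n$. As
idempotents split, $\Hom(P,-)$ is an equivalence from $\A_\infty$ to the
finitely generated projective right $R$-modules. We conclude that
$(V(R),[R])\cong (G^+,u)$. A regular ring with cancellative $V(R)$ is
unit-regular (\cite[Theorem 4.5]{vnrr}), and the result follows on passing to
Grothendieck groups.
\end{proof}

Recall that a non-zero directed group is \emph{simple} if all its non-zero
positive elements are order-units.

\begin{corol}\label{simple}
A countable partially ordered abelian group with order-unit $(G,u)$ is
isomorphic to $(K_0(R),[R])$ for a simple unit-regular ring $R$ if and only if
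$G$ is a simple interpolation group. In this case $R$ can be taken to be a
countable algebra over any given countable field.
\end{corol}
\begin{proof}
The necessity is well known (\cite[Chapter 15]{vnrr}). Let $G$ be a simple
interpolation group. If it has a minimal non-zero positive element, Riesz
decomposition shows that $(G,G^+)\cong(\Z,\Z^+)$, and a matrix algebra over
$k$ will do.

Otherwise $G$ is weakly divisible, as we now check. Any $x>0$ is a sum of two
non-zero positive elements. By simplicity and Riesz decomposition these have a
common lower bound $y>0$. Since $y$ is an order-unit, $x-2y=y_1+\dots+y_m$
with $0\leq y_i\leq y$. Let $y=\sum t_\alpha$ be a common refinement of the
decompositions $y=y_i+(y-y_i)$. Then $x=\sum m_\alpha t_\alpha$ with all
$m_\alpha\geq 2$, so $x\in 2G^++3G^+$.

Theorem \ref{main} now applies. Every non-zero idempotent of the resulting
ring $R$ gives an order-unit of $V(R)$, so it generates $R$ as an ideal. Since
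$R$ is regular, it is simple.
\end{proof}

A commutative monoid is \emph{separative} if $2a=a+b=2b$ implies $a=b$.
Equivalently, $a+c=b+c$ implies $a=b$ whenever $c$ is below multiples of both
$a$ and $b$ (\cite[Lemma 2.1]{agop}). Rings of stable rank one and unital
purely infinite simple rings are $QB$-rings (\cite[\S 3]{qb}).

\begin{corol}\label{qb}
Let $M$ be a countable, simple, separative, conical refinement monoid, let $u$
be a non-zero element of $M$, and let $k$ be a countable field. Then there is
a simple regular $k$-algebra $R$, which is a $QB$-ring, such that
$(V(R),[R])\cong (M,u)$.
\end{corol}
\begin{proof}
If $M$ is cancellative, apply Corollary \ref{simple} to its Grothendieck
group. Otherwise, separativity and simplicity leave only one way for
cancellation to fail, namely $a+c=c$ for some $a\neq 0$ and some $c$. The same
two properties then give $d+a=d$ for all $d\neq 0$. Every element is below a
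multiple of $a$, hence below $a$. So $M\setminus\{0\}$ is a group with neutral
element $a$.

Every countable abelian group with a distinguished element is $(K_0(R),[R])$
for a purely infinite simple regular $k$-algebra $R$, and for such a ring
$V(R)=\{0\}\sqcup K_0(R)$ (\cite[Theorem 8.4 and Corollary 2.2]{agp}). This
completes the proof.
\end{proof}

\begin{rema}
There are simple interpolation groups that are torsion-free of rank one and
not strictly unperforated (\cite{pardo}, \cite{op}). If $R$ realizes one of
them as in Corollary \ref{simple}, then $M_\infty(R)$ is a simple regular ring
with a countable unit, stable rank one and a single state. It thus has all the
defining properties of the class $\mathcal{N}$ of \cite[\S 3]{app} except
strict unperforation.

Our method does not settle the whole Realization Problem. Step 1 of
Proposition \ref{enlarge} fails for groups that have $\Z$ as an ideal
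subquotient. Also, we work with Grothendieck groups throughout, so the
construction gives no information on monoids without cancellation.
\end{rema}

\end{document}
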